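\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\rh}{\rightharpoonup}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\,\mathrm{d}}
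\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\tr}{\mathrm{tr}}

\title{The Bahri--Coron theorem on the Heisenberg group\\ for domains with arbitrary characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical Dirichlet problem for the Kohn Laplacian has a positive solution in every bounded $\cC^{1,1}$ domain of the Heisenberg group whose reduced integral homology is nontrivial. This was known under a flatness condition at the characteristic points of the boundary, and we require none. The result extends to the other groups of Iwasawa type. The main new tool is a nonexistence theorem of Poho\v{z}aev and Esteban--Lions type that holds in every Carnot group and needs no regularity, either of the domain or of the solution at the boundary. In groups of step two it rules out the formation of boundary bubbles.
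\smallskip

\emph{Key words and phrases:} Heisenberg group, Carnot group, critical exponent, characteristic points, global compactness, barycenter spaces.
\smallskip

\emph{2020 Mathematics Subject Classification:} 35R03, 35B33, 35H20, 35B53, 58E05.
\end{abstract}

\section{Introduction}

Let $\G$ be a Carnot group of homogeneous dimension $Q\geq3$, let $\Delta_\G$ be a sub-Laplacian on $\G$, and let $\Omega$ be a domain (a connected open set) in $\G$. We are interested in the problem
\begin{equation}\label{eq:problem}
\begin{cases}
-\Delta_\G u=u^{q-1}\quad\text{in }\Omega,\\
u\geq0,\quad u\in D_0^{1,2}(\Omega),
\end{cases}
\qquad q:=\frac{2Q}{Q-2},
\end{equation}
where $D_0^{1,2}(\Omega)$ is the completion of $\cC_c^\infty(\Omega)$ with respect to the $L^2$-norm of the horizontal gradient. The main example is the Heisenberg group $\Hn=\{(z,t):z=x+iy\in\mathbb C^n,\ t\in\R\}$ with the Kohn Laplacian
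$$\Delta_{\Hn}=\sum_{j=1}^n\big[(\partial_{x_j}+2y_j\partial_t)^2+(\partial_{y_j}-2x_j\partial_t)^2\big].$$
In this case $Q=2n+2$, and \eqref{eq:problem} is the Dirichlet problem for the CR Yamabe equation \cite{jl}.

If $\G=\R^N$, the theorem of Bahri and Coron \cite{bc} provides a positive solution in every smooth bounded domain such that $H_d(\Omega;\Z_2)\neq0$ for some $d\geq1$. Its proof depends on Struwe's description \cite{s} of the Palais--Smale sequences. There, boundary bubbles are excluded because a blow-up of $\Omega$ at the boundary is a half-space, in which the problem has no nontrivial solution.

In $\Hn$ this argument breaks down at the \emph{characteristic points} of $\partial\Omega$, those at which the tangent space is horizontal. Every boundary component with nonzero Euler characteristic contains such points. The dilations of $\Hn$ are quadratic in $t$, so a blow-up at a characteristic point does not flatten the boundary. It produces a region
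\begin{equation}\label{eq:paraboloid}
\{(z,t)\in\Hn:\pm t>h(z)\},
\end{equation}
where $h$ may be any quadratic form. Citti and Uguzzoni \cite{cu} carried the Bahri--Coron theorem over to the Heisenberg setting for domains that are \emph{$H$-flat} at their characteristic points. This is a second order vanishing condition which forces the blow-ups to be half-spaces; see also \cite[Section 5]{ppt}. Our first result shows that no condition at these points is needed.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and let $\Omega$ be a bounded domain of class $\cC^{1,1}$ in $\Hn$. If $H_j(\Omega;\Z)\neq0$ for some $j\geq1$, then \eqref{eq:problem} has a positive solution.
\end{theorem}

Regularity of the boundary is always understood in the Euclidean sense. The topological hypothesis holds whenever $H_d(\Omega;\Z_2)\neq0$ for some $d\geq1$.

\begin{examples}\label{examples}
Theorem \ref{thm:main} applies to the following domains of $\Hn$.
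\begin{itemize}
\item[$(a)$] The Euclidean shell $\{1<|z|^2+t^2<R^2\}$, for any $R>1$. It is not $H$-flat: its blow-up at $(0,1)$ is the nonconvex region $\{t>-\frac12|z|^2\}$.
\item[$(b)$] Any smooth bounded domain whose complement is disconnected. By Alexander duality, $H_{2n}(\Omega;\Z)\neq0$.
\item[$(c)$] For $n\geq2$, a smooth regular neighborhood of a two-dimensional polyhedron obtained by attaching a disk to a circle by a map of degree $3$. Here $H_1(\Omega;\Z)=\Z_3$, although the reduced homology with $\Z_2$-coefficients vanishes.
\end{itemize}
\end{examples}

In the lowest dimension the hypothesis takes a simpler form.

\begin{corollary}\label{cor:H1}
Problem \eqref{eq:problem} has a positive solution in every noncontractible bounded domain of class $\cC^{1,1}$ in $\mathbb H^1$.
\end{corollary}

To prove Theorem \ref{thm:main} we must show that the regions \eqref{eq:paraboloid} carry no solution. In $\R^N$, the nonexistence theorems of Poho\v{z}aev \cite{p} and of Esteban and Lions \cite{el} come from an integration by parts. In a Carnot group that computation involves derivatives of $u$ in nonhorizontal directions, up to the boundary, and Jerison \cite{j1} showed that even harmonic functions may be merely H\"older continuous at the vertex of a nonconvex paraboloid. Garofalo and Lanconelli \cite{gl} proved nonexistence in starshaped domains of $\Hn$ for solutions that are sufficiently regular up to the boundary. The half-spaces of $\Hn$ were treated by Lanconelli and Uguzzoni \cite{lu,u}, and those of groups of Heisenberg type by Bonfiglioli and Uguzzoni \cite{bu}. Garofalo and Vassilev \cite{gv} dealt with starshaped domains satisfying convexity conditions near the characteristic set, and with convex characteristic cones in groups of Iwasawa type; see also \cite{lu2}. The shortage of nonexistence results for the limit domains is among the open problems listed in \cite[Section 1.1]{ppt}.

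Our second result needs no regularity at all. Let $\cG$ be the group of transformations of $\G$ generated by the left translations and the dilations $\Lambda_\eps$, $\eps>0$, and let $|A|$ denote the Lebesgue measure of $A\subset\G$.

\begin{theorem}\label{thm:nonexistence}
Let $\Omega$ be any domain in any Carnot group with $Q\geq 3$. Assume that there is a one-parameter subgroup $(g_s)_{s\in\R}$ of $\cG$ such that
\begin{equation}\label{eq:nested}
g_s\Omega\subset\Omega\quad\text{for all }s\geq0\qquad\text{and}\qquad|\Omega\smallsetminus g_1\Omega|>0.
\end{equation}
Then $u=0$ is the only solution of \eqref{eq:problem}.
\end{theorem}

Write the points of $\G$ in exponential coordinates as $x=(x^{(1)},\ldots,x^{(r)})$, with $x^{(j)}$ in the $j$-th layer $\mathfrak g_j$ of the Lie algebra. By an \emph{epigraph} we mean a set $\{P>0\}$ with
\begin{equation}\label{eq:epigraph}
P(x)=\ell(x^{(j)})-h(x^{(1)},\ldots,x^{(j-1)}),
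\end{equation}
where $1\leq j\leq r$, $\ell$ is a nonzero linear form on $\mathfrak g_j$, and $h$ is continuous (constant if $j=1$). All half-spaces are epigraphs, and so are all the regions \eqref{eq:paraboloid}.

\begin{corollary}\label{cor:nonexistence}
In any Carnot group with $Q\geq3$, $u=0$ is the only solution of \eqref{eq:problem} if
\begin{itemize}
\item[$(i)$] $\Omega$ is an epigraph, or
\item[$(ii)$] $\Omega$ is a domain of finite measure and $\Lambda_\eps\Omega\subset\Omega$ for every $\eps\in(0,1)$.
\end{itemize}
\end{corollary}

From $(i)$ we deduce that Struwe's theorem holds for nonnegative Palais--Smale sequences, with no boundary profiles, in every bounded $\cC^{1,1}$ domain of every group of step two; see Theorem \ref{thm:struwe}. The topological part of the argument then uses a single additional property of the group. If $S$ denotes the best constant in the Folland--Stein inequality \eqref{eq:sobolev}, it reads as follows.
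\begin{itemize}
\item[$(E)$] Every nontrivial solution $w$ of \eqref{eq:problem} with $\Omega=\G$ satisfies $\int_\G w^q=S^{Q/2}$.
\end{itemize}

\begin{theorem}\label{thm:step2}
Let $\G$ be a Carnot group of step two that satisfies $(E)$, and let $\Omega$ be a bounded domain of class $\cC^{1,1}$ in $\G$. If $H_j(\Omega;\Z)\neq0$ for some $j\geq1$, then \eqref{eq:problem} has a positive solution.
\end{theorem}

Since $S$ is attained, $(E)$ holds whenever the positive entire solution of finite energy is unique up to translations and dilations. For the standard sub-Laplacians, this uniqueness was proved by Jerison and Lee \cite{jl} on $\Hn$, by Ivanov, Minchev and Vassilev \cite{imv1,imv2} on the quaternionic Heisenberg groups, and by Lin, in the preprint \cite{lin}, on the octonionic one. These are all the nonabelian groups of Iwasawa type. We do not know whether $(E)$ can be dispensed with.

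\begin{question}
Is Theorem \ref{thm:step2} true in every Carnot group of step two?
\end{question}

Let us describe the proofs. For Theorem \ref{thm:nonexistence} we replace the Poho\v{z}aev identity by a difference quotient. The function $u_s$, obtained by moving a solution $u$ with $g_s$, is an admissible test function with the same norms as $u$, and this forces $u_s-u$ to be of order $s$ in the energy norm. Comparing $u$ with Green potentials, we conclude that the Hadamard variation of the Green operator of $g_s\Omega$ vanishes. Hence this operator does not depend on $s$, contrary to \eqref{eq:nested}.

For Theorem \ref{thm:step2} we follow the barycenter scheme of \cite{bc}, but we apply it to the dual functional, regarded as a function on probability densities. The test maps are then linear, and the estimate for sums of many bubbles follows from an elementary superadditivity inequality. In this way we need neither expansions of the interactions between bubbles, nor information on the Green function near $\partial\Omega$.

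Section \ref{sec:setting} collects notation and known facts. Theorem \ref{thm:nonexistence} and Corollary \ref{cor:nonexistence} are proved in Section \ref{sec:nonexistence}, and the compactness theorem in Section \ref{sec:compactness}. The dual functional is studied in Section \ref{sec:dual}. Section \ref{sec:topology} contains the proofs of Theorems \ref{thm:step2} and \ref{thm:main} and of Corollary \ref{cor:H1}.

\section{The variational setting}\label{sec:setting}

We refer to \cite{blu,f} for background. We identify $\G$ with its Lie algebra $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_r$ through the exponential map, so that Lebesgue measure is a Haar measure. The dilation $\Lambda_\eps$ multiplies $x^{(j)}$ by $\eps^j$, and $Q=\sum_jj\dim\mathfrak g_j$. A basis of $\mathfrak g_1$ gives left invariant vector fields $X_i$, the horizontal gradient $\nabla_\G u=(X_iu)_i$ and the sub-Laplacian $\Delta_\G=\sum_iX_i^2$. We write $\dist$ for the Carnot--Carath\'eodory distance, $B_R(x)$ for its balls, and $|x|_\G:=\dist(x,0)$.

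Let $\langle u,v\rangle:=\int\nabla_\G u\cdot\nabla_\G v$, let $\|\cdot\|$ be the induced norm, and let $|\cdot|_p$ be the norm of $L^p(\G)$. Integrals are taken over $\G$ unless stated otherwise. The Folland--Stein inequality states that
\begin{equation}\label{eq:sobolev}
S|u|_q^2\leq\|u\|^2\qquad\text{for all }u\in D^{1,2}(\G):=D^{1,2}_0(\G),
\end{equation}
where $S>0$ is the optimal constant. The embedding of $D^{1,2}(\G)$ into $L^2_{\rm loc}(\G)$ is compact. Functions in $D_0^{1,2}(\Omega)$ are extended by zero. A solution of \eqref{eq:problem} is, by definition, a nonnegative critical point of
$$J(u):=\frac12\|u\|^2-\frac1q|u|_q^q,\qquad u\in D_0^{1,2}(\Omega).$$
By \eqref{eq:sobolev}, every nontrivial solution satisfies
\begin{equation}\label{eq:gap}
\|u\|^2=|u|_q^q\geq S^{Q/2}.
\end{equation}

The elements of $\cG$ are the maps $g=g_{\xi,\eps}:x\mapsto\xi\cdot\Lambda_\eps x$, with $\xi\in\G$ and $\eps>0$. Set $q':=\frac q{q-1}$ and
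$$gu:=\eps^{-\frac{Q-2}2}\,u\circ g^{-1}\quad\text{for }u\in L^q(\G),\qquad g_*f:=\eps^{-\frac{Q+2}2}\,f\circ g^{-1}\quad\text{for }f\in L^{q'}(\G).$$
The first formula defines a strongly continuous isometric action on $L^q(\G)$ and on $D^{1,2}(\G)$, the second one does so on $L^{q'}(\G)$, and $\int(g_*f)(gu)=\int fu$. We write $g_k\to\infty$ if $(g_k)$ has no convergent subsequence in $\cG$. In that case $g_ku\rh0$ weakly in $D^{1,2}(\G)$ for every $u\in D^{1,2}(\G)$, as is seen by taking first $u\in\cC_c^\infty(\G)$.

For an open set $\Theta\subset\G$, the Green operator $K_\Theta:L^{q'}(\G)\to D_0^{1,2}(\Theta)$ is the bounded linear map defined by
$$\langle K_\Theta f,\vp\rangle=\int f\vp\qquad\text{for all }\vp\in D_0^{1,2}(\Theta).$$
It satisfies $K_{g\Theta}(g_*f)=gK_\Theta f$ for $g\in\cG$. If $\Theta'\subset\Theta$, then $K_{\Theta'}f$ is the orthogonal projection of $K_\Theta f$ onto $D_0^{1,2}(\Theta')$. Therefore
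\begin{equation}\label{eq:pythagoras}
\int f\,(K_\Theta f-K_{\Theta'}f)=\|K_\Theta f-K_{\Theta'}f\|^2.
\end{equation}
We use the following known facts, valid in every Carnot group with $Q\geq3$.
\begin{itemize}
\item[$(F_1)$] \emph{Weak maximum principle.} If $f\geq0$ and $\Theta'\subset\Theta$, then $0\leq K_{\Theta'}f\leq K_\Theta f$.
\item[$(F_2)$] \emph{Strong maximum principle} \cite{blu}. If $\Theta$ is connected, $u\in D_0^{1,2}(\Theta)\smallsetminus\{0\}$, $u\geq0$ and $-\Delta_\G u\geq0$ in $\Theta$, then $u$ has a positive essential infimum on each compact subset of $\Theta$. In particular, the nontrivial solutions of \eqref{eq:problem} are positive.
\item[$(F_3)$] \emph{Fundamental solution} \cite{f,blu}. The operator $\Delta_\G$ is hypoelliptic. There is a function $\Gamma$, with $c|x|_\G^{2-Q}\leq\Gamma(x)\leq C|x|_\G^{2-Q}$, such that for every bounded $f$ with compact support $K_\G f$ is the continuous function $x\mapsto\int\Gamma(y^{-1}x)f(y)\dd y$.
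\item[$(F_4)$] \emph{Extremals} \cite{gv,v,bu}. There is a positive continuous $U\in D^{1,2}(\G)$ with $|U|_q=1$, $\|U\|^2=S$ and $U(x)\leq C_1(1+|x|_\G)^{2-Q}$. On $\Hn$ one may take a multiple of $((1+|z|^2)^2+t^2)^{-n/2}$; see \cite{jl}.
\end{itemize}
Here and below, $c$ and $C$ are positive constants that may change from line to line.

\section{A difference quotient estimate and a nonexistence result}\label{sec:nonexistence}

Throughout this section $\G$ has arbitrary step, and $\Omega$ and $(g_s)$ satisfy \eqref{eq:nested}. The norm in the next lemma is taken over the whole group, so the estimate includes the layer $\Omega\smallsetminus g_s\Omega$. It plays the role of the vanishing of the normal derivative in the classical argument.

\begin{lemma}\label{lem:quotient}
If $u$ solves \eqref{eq:problem}, then there is $C>0$ such that $\|g_su-u\|\leq Cs$ for all $s\in(0,1]$.
\end{lemma}

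\begin{proof}
For $s>0$, the function $u_s:=g_su$ belongs to $D_0^{1,2}(g_s\Omega)\subset D_0^{1,2}(\Omega)$, and it satisfies $\|u_s\|=\|u\|$ and $|u_s|_q=|u|_q$. Testing the equation with $u-u_s$ and using Taylor's formula, we get
\begin{align}
\|u_s-u\|^2&=2\langle u,u-u_s\rangle=2\int u^{q-1}(u-u_s)=\frac2q\int\big[u_s^q-u^q-qu^{q-1}(u_s-u)\big]\nonumber\\
&\leq(q-1)\int(u+u_s)^{q-2}(u_s-u)^2.\label{eq:reverse}
\end{align}
Suppose that $\|u_{s_k}-u\|/s_k\to\infty$ for some $s_k\in(0,1]$. Then $s_k\to0$. Set $w_k:=(u_{s_k}-u)/\|u_{s_k}-u\|$. For each $\psi\in\cC_c^\infty(\G)$,
$$\int(u_s-u)\psi=\int u\,\big((g_{-s})_*\psi-\psi\big)=O(s).$$
Hence $w_k\to0$ in the sense of distributions. As $\|w_k\|=1$, it follows that $w_k\to0$ in $L^2_{\rm loc}(\G)$, and so $w_k^2\rh0$ weakly in $L^{q/2}(\G)$. On the other hand, $(u+u_{s_k})^{q-2}\to(2u)^{q-2}$ strongly in the dual space $L^{q/(q-2)}(\G)$. Now \eqref{eq:reverse} gives
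$$1\leq(q-1)\int(u+u_{s_k})^{q-2}w_k^2\to0,$$
which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexistence}]
Suppose that $u$ is a nontrivial solution. For $f\in\cC_c^\infty(\G)$ and $s\in\R$, let $f_s:=(g_{-s})_*f$ and
$$e_f(s):=\int f\,K_{g_s\Omega}f=\int f_s\,K_\Omega f_s.$$
The curve $s\mapsto f_s$ is of class $\cC^1$ in $L^{q'}(\G)$. So the second expression shows that $e_f\in\cC^1(\R)$ and that
\begin{equation}\label{eq:group}
e_f(s+t)=e_{f_s}(t)\qquad\text{for all }s,t\in\R.
\end{equation}

\textbf{Step 1:} If $f\in\cC_c^\infty(\Omega)$ and $f\geq0$, then $e_f'(0)=0$.

For $s\in(0,1]$ let $h_s:=K_\Omega f-K_{g_s\Omega}f\in D_0^{1,2}(\Omega)$. This function is nonnegative by $(F_1)$, and it is orthogonal to $g_su\in D_0^{1,2}(g_s\Omega)$. By $(F_2)$, there is $C_f>0$ such that $f\leq C_fu^{q-1}$. Thus, \eqref{eq:pythagoras} and Lemma \ref{lem:quotient} yield
$$\|h_s\|^2=\int fh_s\leq C_f\int u^{q-1}h_s=C_f\langle u,h_s\rangle=C_f\langle u-g_su,h_s\rangle\leq C_fCs\,\|h_s\|.$$
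Therefore $e_f(0)-e_f(s)=\|h_s\|^2=O(s^2)$ as $s\to0^+$, and $e'_f(0)=0$.
\smallskip

\textbf{Step 2:} Conclusion.

Fix $f\in\cC_c^\infty(\Omega)$ with $f\geq0$ and $f\neq0$. If $s\leq0$, then $f_s$ is nonnegative and its support $g_{-s}(\supp f)$ is contained in $\Omega$. By \eqref{eq:group} and Step 1, $e_f'(s)=e_{f_s}'(0)=0$ for all $s\leq0$. Hence $e_f(-1)=e_f(0)$. Setting $\Theta:=g_{-1}\Omega\supset\Omega$, we derive from \eqref{eq:pythagoras} that $K_\Theta f=K_\Omega f$. So $K_\Theta f$ vanishes a.e.\ in $\Theta\smallsetminus\Omega$, a set of positive measure by \eqref{eq:nested}. Since $\Theta$ is connected, this contradicts $(F_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonexistence}]
$(i):$ An epigraph is homeomorphic to a half-space, so it is a domain. Given $P$ as in \eqref{eq:epigraph}, choose $A\in\mathfrak g_j$ with $\ell(A)=1$ and let $g_s(x):=\exp(sA)\cdot x$. By the Baker--Campbell--Hausdorff formula, $g_s$ leaves $x^{(1)},\ldots,x^{(j-1)}$ unchanged and adds $sA$ to $x^{(j)}$. Therefore
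\begin{equation}\label{eq:shift}
P\circ g_s=P+s,
\end{equation}
and \eqref{eq:nested} follows.

$(ii):$ Take $g_s:=\Lambda_{e^{-s}}$ and note that $|g_1\Omega|=e^{-Q}|\Omega|<|\Omega|$.
\end{proof}

\section{Decomposition of nonnegative Palais--Smale sequences}\label{sec:compactness}

From now on $\G$ has step two, its points are written as $x=(z,t)\in\mathfrak g_1\oplus\mathfrak g_2$, and $\Omega$ is a bounded domain of class $\cC^{1,1}$. By an \emph{entire solution} we mean a nontrivial solution of \eqref{eq:problem} with $\Omega$ replaced by $\G$. The Dirac measure at $\xi$ is denoted by $\delta_\xi$.

\begin{theorem}\label{thm:struwe}
Let $(u_k)$ be a sequence of nonnegative functions in $D_0^{1,2}(\Omega)$ such that $(J(u_k))$ is bounded and $J'(u_k)\to0$. Then, along a subsequence, there are a solution $u$ of \eqref{eq:problem}, possibly zero, an integer $m\geq0$, entire solutions $w_1,\ldots,w_m$, points $\xi_{i,k}\in\Omega$ with $\xi_{i,k}\to\xi_i\in\overline\Omega$, and numbers $\eps_{i,k}\to0^+$, such that
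\begin{itemize}
\item[$(i)$] $\eps_{i,k}^{-1}\dist(\xi_{i,k},\partial\Omega)\to\infty$ for $i=1,\ldots,m$,
\item[$(ii)$] $\|u_k-u-\sum_{i=1}^mg_{\xi_{i,k},\eps_{i,k}}w_i\|\to0$,
\item[$(iii)$] $u_k^q\dd x\rh u^q\dd x+\sum_{i=1}^m|w_i|_q^q\,\delta_{\xi_i}$ weakly as measures on $\overline\Omega$.
\end{itemize}
\end{theorem}

The extraction of the profiles follows a well known pattern \cite{s,g}; for $\Hn$ see \cite{c,ppt}. What is new is that all of them are entire solutions, whatever the characteristic points of $\Omega$ may be. We begin by identifying the blow-ups of $\Omega$. Fix $\phi\in\cC^{1,1}_{\rm loc}(\G)$ such that $\Omega=\{\phi>0\}$ and the Euclidean differential of $\phi$ does not vanish on $\{\phi=0\}$.

\begin{lemma}\label{lem:tangent}
Let $\xi_k\to\xi$ in $\G$ and $\eps_k\to0^+$. Then, along a subsequence, there are $\lambda_k>0$ such that $\lambda_k^{-1}\phi\circ g_{\xi_k,\eps_k}$ converges locally uniformly to a function $P$ which is either a nonzero constant or of the form \eqref{eq:epigraph}.
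\end{lemma}

\begin{proof}
The functions $\phi_k(x):=\phi(\xi_k\cdot x)$ are bounded in $\cC^{1,1}_{\rm loc}(\G)$. Let $c_k:=\phi_k(0)$, $a_k:=\partial_z\phi_k(0)$, $b_k:=\partial_t\phi_k(0)$ and
$$R_k(z):=\eps_k^{-2}\big(\phi_k(\eps_kz,0)-c_k-\eps_ka_k\cdot z\big).$$
Then $R_k(0)=0$ and $|\partial_zR_k(z)|\leq C|z|$ if $|z|\leq\eps_k^{-1}$. Moreover, locally uniformly in $(z,t)$,
$$\phi_k(\eps_kz,\eps_k^2t)=c_k+\eps_ka_k\cdot z+\eps_k^2\big(R_k(z)+b_k\cdot t\big)+O(\eps_k^3).$$
Set $\lambda_k:=|c_k|+\eps_k|a_k|+\eps_k^2$. By the Arzel\`a--Ascoli theorem, a subsequence of $\lambda_k^{-1}\phi\circ g_{\xi_k,\eps_k}$ converges locally uniformly to
$$P(z,t)=c_0+a\cdot z+\sigma\big(R(z)+b\cdot t\big),\qquad|c_0|+|a|+\sigma=1,$$
where $R$ is continuous, $b=\lim b_k$ and $\sigma=\lim\eps_k^2/\lambda_k$. If $\sigma=0$, then either $P=\pm1$, or $P$ has the form \eqref{eq:epigraph} with $j=1$. If $\sigma>0$, then $\lambda_k=O(\eps_k^2)$, so $c_k\to0$ and $a_k\to0$. Hence $\phi(\xi)=0$, and the differential of $x\mapsto\phi(\xi\cdot x)$ at the origin is $(0,b)$. It follows that $b\neq0$, and $P$ has the form \eqref{eq:epigraph} with $j=2$.
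\end{proof}

A sequence $(u_k)$ as in Theorem \ref{thm:struwe} is bounded, because $(\frac q2-1)\|u_k\|^2=qJ(u_k)-J'(u_k)u_k$.

\begin{lemma}\label{lem:profile}
Let $(u_k)$ be as in Theorem \ref{thm:struwe}. Assume that $g_k=g_{\xi_k,\eps_k}\to\infty$ and $g_k^{-1}u_k\rh w\neq0$ weakly in $D^{1,2}(\G)$. Then $w$ is an entire solution and, along a subsequence, $\eps_k\to0$, $\xi_k\in\Omega$ and $\eps_k^{-1}\dist(\xi_k,\partial\Omega)\to\infty$.
\end{lemma}

\begin{proof}
The function $g_k^{-1}u_k$ vanishes outside $\Omega_k:=g_k^{-1}\Omega$. As $w\neq0$, there are $R,c>0$ such that $|\Omega_k\cap B_R(0)|\geq c$ for large $k$. So $\eps_k^{-Q}|\Omega|\geq c$ and $\dist(\xi_k,\Omega)\leq R\eps_k$. Thus $(\eps_k)$ and $(\xi_k)$ are bounded, and $g_k\to\infty$ forces $\eps_k\to0$.

Pass to a subsequence for which Lemma \ref{lem:tangent} yields a limit $P$, and set $\Theta:=\{P>0\}$. Each compact subset of $\Theta$ is contained in $\Omega_k$ for large $k$, each compact subset of $\{P<0\}$ is disjoint from $\Omega_k$ for large $k$, and $\{P=0\}$ has measure zero. Therefore $w=0$ a.e.\ outside $\Theta$. Clearly $w\geq0$, and passing to the limit in $J'(u_k)(g_k\psi)=o(1)$ we obtain
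$$\langle w,\psi\rangle=\int w^{q-1}\psi\qquad\text{for all }\psi\in\cC_c^\infty(\Theta).$$

Suppose that $P$ has the form \eqref{eq:epigraph}, and let $(\tau_s)$ be the left translations satisfying $P\circ\tau_s=P+s$, as in \eqref{eq:shift}. For $s>0$, the function $\tau_sw$ vanishes a.e.\ outside the closed set $\{P\geq s\}\subset\Theta$. Cutting off at infinity, we see that it is a limit of elements of $D^{1,2}(\G)$ with compact support in $\Theta$, so $\tau_sw\in D_0^{1,2}(\Theta)$. Letting $s\to0$ we get $w\in D_0^{1,2}(\Theta)$. Then $w$ is a nontrivial solution in an epigraph, which is impossible by Corollary \ref{cor:nonexistence}.

Hence $P$ is constant, and it is positive because $w\neq0$. So $\Theta=\G$ and, for every $R>0$, we have $B_{R\eps_k}(\xi_k)\subset\Omega$ if $k$ is large.
\end{proof}

The next lemma is known. We include a short proof, based on the method of Hedberg \cite{h}.

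\begin{lemma}\label{lem:cocompact}
If $(v_k)$ is bounded in $D^{1,2}(\G)$ and $|v_k|_q\not\to0$, then there are $g_k\in\cG$ such that a subsequence of $(g_k^{-1}v_k)$ has a nonzero weak limit.
\end{lemma}

\begin{proof}
For $v\in D^{1,2}(\G)$, let $v_{x,\eps}$ be the average of $v$ over $B_\eps(x)$ and let $b(v):=\sup_{x,\eps}\eps^{(Q-2)/2}|v_{x,\eps}|$. Adding the Poincar\'e inequalities \cite{j2} on the balls $B_{2^{-i}\eps}(x)$, $i\geq0$, we get
$$|v(x)|\leq C\eps\,\mathcal M(x)+\eps^{\frac{2-Q}2}b(v)\qquad\text{for a.e. }x\text{ and all }\eps>0,$$
where $\mathcal M$ is the Hardy--Littlewood maximal function of $|\nabla_\G v|$. Minimizing in $\eps$ gives $|v|^q\leq Cb(v)^{q-2}\mathcal M^2$, and the maximal theorem gives $|v|_q^q\leq Cb(v)^{q-2}\|v\|^2$. So, along a subsequence, there are $g_k\in\cG$ such that the average of $g_k^{-1}v_k$ over $B_1(0)$ stays away from zero.
\end{proof}

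\begin{proof}[Proof of Theorem \ref{thm:struwe}]
We pass to subsequences whenever needed. The weak limit $u$ of $(u_k)$ solves \eqref{eq:problem}. Set $w_0:=u$ and $g_{0,k}:=\mathrm{id}$. Assume that, for some $m\geq0$, we have found $g_{i,k}\in\cG$ such that
$$g_{i,k}^{-1}u_k\rh w_i\qquad\text{and}\qquad g_{i,k}^{-1}g_{j,k}\to\infty\qquad\text{for }i,j\in\{0,\ldots,m\},\ i\neq j,$$
with $w_1,\ldots,w_m\neq0$. By Lemma \ref{lem:profile}, $w_1,\ldots,w_m$ are entire solutions and the parameters of $g_{1,k},\ldots,g_{m,k}$ satisfy $(i)$. Let $v_k:=u_k-\sum_{i=0}^mg_{i,k}w_i$. Then $g_{i,k}^{-1}v_k\rh0$ for $i=0,\ldots,m$, and
\begin{equation}\label{eq:splitting}
\|u_k\|^2=\sum_{i=0}^m\|w_i\|^2+\|v_k\|^2+o(1).
\end{equation}
If $|v_k|_q\not\to0$, Lemma \ref{lem:cocompact} gives $g_{m+1,k}\in\cG$ with $g_{m+1,k}^{-1}v_k\rh w_{m+1}\neq0$. Since $g_{i,k}^{-1}v_k\rh0$ and the action is strongly continuous, $g_{i,k}^{-1}g_{m+1,k}\to\infty$ for all $i\leq m$. Hence $g_{m+1,k}^{-1}u_k\rh w_{m+1}$, and we may replace $m$ by $m+1$. By \eqref{eq:gap} and \eqref{eq:splitting}, this can be done only finitely many times. So we arrive at an $m$ for which $|v_k|_q\to0$.

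For $a_i\geq0$ one has $0\leq(\sum_ia_i)^q-\sum_ia_i^q\leq C\sum_{i\neq j}a_i^{q-1}a_j$. Moreover, $\int(g_{i,k}w_i)^{q-1}g_{j,k}w_j\to0$ if $i\neq j$. It follows that
$$u_k^q-\sum_{i=0}^m(g_{i,k}w_i)^q\to0\qquad\text{in }L^1(\G).$$
This proves $(iii)$. It also gives $\|u_k\|^2=|u_k|_q^q+o(1)=\sum_{i=0}^m\|w_i\|^2+o(1)$, and $(ii)$ follows from \eqref{eq:splitting}.
\end{proof}

\section{The dual functional}\label{sec:dual}

Set $K:=K_\Omega$, $\theta:=\frac1{q'}=\frac{Q+2}{2Q}$ and
$$\cP:=\Big\{\rho\in L^1(\Omega):\rho\geq0,\ \int\rho=1\Big\},$$
with the topology of $L^1(\Omega)$. The map $\rho\mapsto\rho^\theta$ is a homeomorphism of $\cP$ onto the nonnegative part of the unit sphere of $L^{q'}(\Omega)$. Define the continuous functions
$$I(\rho):=\int\rho^\theta K\rho^\theta=\|K\rho^\theta\|^2\qquad\text{and}\qquad\mathcal E(\rho):=\big(S\,I(\rho)\big)^{-Q/2},$$
and write $\cP^{\leq a}:=\{\rho\in\cP:\mathcal E(\rho)\leq a\}$. By \eqref{eq:sobolev}, $0<I\leq S^{-1}$. Hence $\mathcal E\geq1$.

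Let $\mathrm{Prob}(\overline\Omega)$ be the space of probability measures on $\overline\Omega$. Its weak topology is induced by the Kantorovich distance
$$W(\mu,\nu):=\sup\Big\{\int\vp\dd(\mu-\nu):\vp\text{ is $1$-Lipschitz for the Euclidean metric}\Big\},$$
whose balls are convex. The inclusion $\cP\hookrightarrow\mathrm{Prob}(\overline\Omega)$ is continuous. We identify the $m$-th symmetric product of $\overline\Omega$ with
$$\Sigma_m:=\Big\{\frac1m\sum_{i=1}^m\delta_{x_i}:x_1,\ldots,x_m\in\overline\Omega\Big\}\subset\mathrm{Prob}(\overline\Omega).$$

Instead of a gradient flow we use the nonlinear power iteration (cf.\ \cite{b}), that is, the continuous map
$$T:\cP\to\cP,\qquad T\rho:=\frac{u^q}{|u|_q^q},\quad\text{where }u:=K\rho^\theta.$$

\begin{lemma}\label{lem:homotopy}
There is a homotopy $T_s:\cP\to\cP$, $s\in[0,1]$, with $T_0=\mathrm{id}$, $T_1=T$ and $\mathcal E\circ T_s\leq\mathcal E$ for all $s$.
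\end{lemma}

\begin{proof}
Let $f:=\rho^\theta$, $u:=Kf$ and $\hat f:=(T\rho)^\theta=(u/|u|_q)^{q-1}$. By H\"older's inequality, $I(\rho)=\int fu\leq|u|_q=\int\hat fu$. For $f_s:=(1-s)f+s\hat f$ we have $0<|f_s|_{q'}\leq1$ and
\begin{equation}\label{eq:increase}
\int f_sKf_s=I(\rho)+2s\big(|u|_q-I(\rho)\big)+s^2\|K\hat f-u\|^2\geq I(\rho).
\end{equation}
So $T_s\rho:=(f_s/|f_s|_{q'})^{q'}$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:deformation}
Assume that $(E)$ holds and that \eqref{eq:problem} has no nontrivial solution.
\begin{itemize}
\item[$(a)$] If $[a,b]\subset(1,\infty)$ contains no integer, then $T^j(\cP^{\leq b})\subset\cP^{\leq a}$ for some $j\in\mathbb N$.
\item[$(b)$] Given an integer $m\geq1$ and $\sigma>0$, there is $\eta>0$ such that $W(\rho,\Sigma_m)<\sigma$ for every $\rho\in\cP$ with $\mathcal E(\rho)\leq m+\eta$ and $\mathcal E(T\rho)\geq m-\eta$.
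\end{itemize}
\end{lemma}

\begin{proof}
We claim that, if $\mathcal E(\rho_k)$ and $\mathcal E(T\rho_k)$ have the same finite limit $e$, then $e$ is a positive integer and $W(\rho_k,\Sigma_e)\to0$ along a subsequence. The claim gives $(b)$ by contradiction. It also shows that $\mathcal E-\mathcal E\circ T$ has a positive infimum on $\{a\leq\mathcal E\leq b\}$, which gives $(a)$.

Let $f_k,u_k,\hat f_k$ be associated with $\rho_k$ as in the previous proof, and let $\kappa:=\lim I(\rho_k)=S^{-1}e^{-2/Q}$. From \eqref{eq:increase} with $s=1$ we get $|u_k|_q\to\kappa$ and $\|K\hat f_k-u_k\|\to0$. Hence the bounded sequence of nonnegative functions $v_k:=\kappa^{-\frac{q-1}{q-2}}u_k$ satisfies
$$\|J'(v_k)\|=\|v_k-Kv_k^{q-1}\|\to0\qquad\text{and}\qquad|v_k|_q^q\to\kappa^{-\frac q{q-2}}=\kappa^{-Q/2}=eS^{Q/2}.$$
By Theorem \ref{thm:struwe} and our assumptions, $v_k^q\dd x\rh S^{Q/2}\sum_{i=1}^m\delta_{\xi_i}$ along a subsequence. So $e=m$ and $W(T\rho_k,\Sigma_m)\to0$. Finally,
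$$|f_k+\hat f_k|_{q'}\geq\frac1{|u_k|_q}\int(f_k+\hat f_k)u_k\to2.$$
Since $L^{q'}$ is uniformly convex, $|f_k-\hat f_k|_{q'}\to0$. Therefore $|\rho_k-T\rho_k|_1\to0$, and the claim follows.
\end{proof}

Next we construct the test maps. Given a nonempty compact set $M\subset\Omega$, its $m$-th barycenter space is
$$\cB_m:=\Big\{\sum_{i=1}^mt_i\delta_{x_i}:x_i\in M,\ t_i\geq0,\ \sum_{i=1}^mt_i=1\Big\}\subset\mathrm{Prob}(M).$$
As $2\theta=1+\frac2Q>1$, strict convexity shows that the weights $t=(t_1,\ldots,t_m)$ satisfy
\begin{equation}\label{eq:weights}
N(t):=\Big(\sum_{i=1}^mt_i^{2\theta}\Big)^{-Q/2}\leq m,\qquad\text{with equality only if }t_1=\cdots=t_m=\frac1m.
\end{equation}

\begin{proposition}\label{prop:test}
For all small $\eps>0$ there are continuous maps $\Phi_\eps:\mathrm{Prob}(M)\to\cP$ with the following properties:
\begin{itemize}
\item[$(a)$] $\sup_\mu W(\Phi_\eps(\mu),\mu)\to0$ as $\eps\to0$.
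\item[$(b)$] $\mathcal E\big(\Phi_\eps(\sum_{i=1}^mt_i\delta_{x_i})\big)\leq(1+C\eps^{Q-2})N(t)$, with $C$ independent of $\eps$, $m$, $x_i$ and $t_i$.
\item[$(c)$] There is an integer $m_0\geq2$ such that $\max_{\cB_{m_0}}\mathcal E\circ\Phi_\eps<m_0$ for all sufficiently small $\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $M_R:=\{x:\dist(x,M)\leq R\}$ and fix $R>0$ with $M_{2R}\subset\Omega$. Set
$$\Gamma_0:=\sup_{|x|_\G\geq R}\Gamma(x)\qquad\text{and}\qquad\Gamma^+:=\max\{\Gamma-\Gamma_0,0\}.$$
The constants $c,C$ in this proof, with or without indices, do not depend on $\eps$, $m$, $x_i$ or $t_i$.
\smallskip

\textbf{Step 1:} A superadditive lower bound for $I$.

Let $h\geq0$ be bounded and supported in $M_R$. By $(F_3)$, $K_\G h\leq\Gamma_0\int h$ outside $M_{2R}$. So $\psi:=(K_\G h-Kh-\Gamma_0\int h)^+$ is supported in $M_{2R}$ and belongs to $D_0^{1,2}(\Omega)$. Since $K_\G h-Kh$ is orthogonal to this space, $\|\psi\|^2=\langle K_\G h-Kh,\psi\rangle=0$. Thus
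$$Kh(x)\geq\int\big(\Gamma(y^{-1}x)-\Gamma_0\big)h(y)\dd y.$$
This holds at every $x\in\Omega$, because $K_\G h-Kh$ is $\Delta_\G$-harmonic in $\Omega$, and so both sides are continuous there. Now let $f\geq0$ be bounded and supported in $M_R$, and fix $x\in\Omega$. Taking as $h$ the restriction of $f$ to $\{y:\Gamma(y^{-1}x)>\Gamma_0\}$, we obtain $Kf(x)\geq Kh(x)\geq\int\Gamma^+(y^{-1}x)f(y)\dd y$. Consequently,
\begin{equation}\label{eq:I0}
I(\rho)\geq I_0(\rho):=\iint\Gamma^+(y^{-1}x)\big(\rho(x)\rho(y)\big)^\theta\dd x\dd y
\end{equation}
for every bounded $\rho\in\cP$ supported in $M_R$.

We use the same formula to define $I_0$ for bounded nonnegative functions of any mass supported in $M_R$. It is homogeneous of degree $2\theta$. For $a,b,a',b'\geq0$ we have
\begin{equation}\label{eq:elementary}
\big((a+a')(b+b')\big)^\theta\geq\big(\sqrt{ab}+\sqrt{a'b'}\big)^{2\theta}\geq(ab)^\theta+(a'b')^\theta.
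\end{equation}
Therefore
\begin{equation}\label{eq:superadditive}
I_0(\rho+\rho')\geq I_0(\rho)+I_0(\rho').
\end{equation}
Furthermore, if $a>0$ and $b'>0$, then one of the inequalities in \eqref{eq:elementary} is strict. Indeed, equality in the first one means that $a'b=ab'>0$. Then $ab$ and $a'b'$ are both positive, and the second one is strict because $2\theta>1$.
\smallskip

\textbf{Step 2:} Definition of $\Phi_\eps$ and proof of $(a)$ and $(b)$.

Let $U$ and $C_1$ be as in $(F_4)$, and set $\lambda:=C_1(\eps/R)^{Q-2}$ and $\vp:=(U-\lambda)^+$. Then $\vp$ vanishes outside $B_{R/\eps}(0)$ and $\|\vp\|^2\leq S$. Since $U^{q-1}$ is integrable,
$$1\geq|\vp|_q^q\geq1-q\lambda\int U^{q-1}\geq1-C\eps^{Q-2}.$$
For $\xi\in M$ let $\vp_\xi:=g_{\xi,\eps}\vp/|\vp|_q$ and $\rho_\xi:=\vp_\xi^q$. The map $\xi\mapsto\rho_\xi$ is continuous from $M$ to $\cP$, each $\rho_\xi$ is supported in $M_R$, and $W(\rho_\xi,\delta_\xi)\to0$ uniformly in $\xi$ as $\eps\to0$. Hence
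$$\Phi_\eps(\mu):=\int_M\rho_\xi\dd\mu(\xi)$$
is continuous and satisfies $(a)$. For small $\eps$ we also have
\begin{equation}\label{eq:size}
\rho_\xi\leq C\eps^{-Q}\ \text{ in }\G,\qquad\rho_\xi\geq c\eps^{-Q}\ \text{ in }B_\eps(\xi),\qquad\int\rho_\xi^\theta\leq C\eps^{\frac{Q-2}2}.
\end{equation}
From $1=\int\rho_\xi^\theta\vp_\xi=\langle K_\G\rho_\xi^\theta,\vp_\xi\rangle$ we get $\|K_\G\rho_\xi^\theta\|^2\geq\|\vp_\xi\|^{-2}\geq S^{-1}|\vp|_q^2$. As $\Gamma^+\geq\Gamma-\Gamma_0$, it follows that
\begin{equation}\label{eq:one}
I_0(\rho_\xi)\geq\|K_\G\rho_\xi^\theta\|^2-\Gamma_0\Big(\int\rho_\xi^\theta\Big)^2\geq S^{-1}-C_2\eps^{Q-2}.
\end{equation}
By \eqref{eq:I0}, \eqref{eq:superadditive} and \eqref{eq:one}, $I(\sum_it_i\rho_{x_i})\geq(S^{-1}-C_2\eps^{Q-2})\sum_it_i^{2\theta}$. This gives $(b)$.
\smallskip

\textbf{Step 3:} The gain produced by two nearby points.

Let $0<\eps\leq r$, let $x_1,x_2\in M$ satisfy $\dist(x_1,x_2)\leq r$, and let $t_1,t_2\in[\frac1{2m},\frac2m]$. For $x\in B_\eps(x_1)$ and $y\in B_\eps(x_2)$, set
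$$(a,b,a',b'):=m\eps^Q\big(t_1\rho_{x_1}(x),\ t_1\rho_{x_1}(y),\ t_2\rho_{x_2}(x),\ t_2\rho_{x_2}(y)\big).$$
By \eqref{eq:size}, this point lies in a fixed compact set on which $a>0$ and $b'>0$. On that set, the difference between the first and the last expression in \eqref{eq:elementary} has a positive minimum. Moreover, $\dist(x,y)\leq3r$, so $\Gamma^+(y^{-1}x)\geq c_3r^{2-Q}-\Gamma_0$. For all other pairs $(x,y)$ we simply use \eqref{eq:elementary}. As $|B_\eps(x_1)|\,|B_\eps(x_2)|\,(m\eps^Q)^{-2\theta}=c\,m^{-2\theta}\eps^{Q-2}$, we obtain
\begin{equation}\label{eq:two}
I_0(t_1\rho_{x_1}+t_2\rho_{x_2})\geq t_1^{2\theta}I_0(\rho_{x_1})+t_2^{2\theta}I_0(\rho_{x_2})+c_4\big(c_3r^{2-Q}-\Gamma_0\big)m^{-2\theta}\eps^{Q-2},
\end{equation}
where $c_3,c_4>0$ are also independent of $r$. Note that $x_1=x_2$ is allowed.
\smallskip

\textbf{Step 4:} Proof of $(c)$.

Fix $r>0$ such that $c_4(c_3r^{2-Q}-\Gamma_0)\geq8C_2$. Partition $M$ into finitely many sets of diameter at most $r$, say $L$ of them, and take $m=m_0:=2L$. Let $\mu=\sum_{i=1}^mt_i\delta_{x_i}\in\cB_m$.

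If some $t_i$ lies outside $[\frac1{2m},\frac2m]$, then \eqref{eq:weights} and compactness give $N(t)\leq m-\gamma$, with $\gamma>0$ depending only on $m$ and $Q$. So $(b)$ yields $\mathcal E(\Phi_\eps(\mu))<m$ for $\eps$ below a threshold independent of $\mu$.

Otherwise, we group in pairs the indices $i$ whose points $x_i$ lie in the same set of the partition. At most $L$ indices are left over, so there are at least $m/4$ disjoint pairs, and \eqref{eq:two} applies to each of them. Using \eqref{eq:I0}, \eqref{eq:superadditive}, \eqref{eq:one} and $\sum_it_i^{2\theta}\geq m^{1-2\theta}$, we get
$$I(\Phi_\eps(\mu))\geq\big(S^{-1}-C_2\eps^{Q-2}\big)m^{1-2\theta}+2C_2\,m^{1-2\theta}\eps^{Q-2}>S^{-1}m^{-2/Q}.$$
Again $\mathcal E(\Phi_\eps(\mu))<m$. Since $\cB_m$ is compact, $(c)$ follows.
\end{proof}

\section{The effect of the topology}\label{sec:topology}

We now assume that $H_j(\Omega;\Z)\neq0$ for some $j\geq1$. Since $\overline\Omega$ is a compact $\cC^1$ manifold with boundary, it is triangulable and $\Omega\hookrightarrow\overline\Omega$ is a homotopy equivalence. In particular, $H_j(\Omega;\Z)$ is finitely generated. If it is infinite or has even order, then $H_j(\Omega;\Z_2)\neq0$. Otherwise it has $p$-torsion for an odd prime $p$, and both $H_j(\Omega;\Z_p)$ and $H_{j+1}(\Omega;\Z_p)$ are nontrivial, by the universal coefficient theorem. In either case there are a field $\F$ and an integer $d\geq1$ such that
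\begin{equation}\label{eq:parity}
H_d(\Omega;\F)\neq0\qquad\text{and}\qquad(-1)^{d+1}=1\ \text{ in }\F.
\end{equation}
All homology and cohomology groups below have coefficients in $\F$.

Represent a nonzero class of $H_d(\Omega)$ by a simplicial cycle in a rectilinear triangulation of $\Omega$, and add edges to its support to make it connected. This gives a connected compact polyhedron $M\subset\Omega$ of dimension $d$, and classes $v\in H_d(M)$ and $\omega\in H^d(\overline\Omega)$, such that
\begin{equation}\label{eq:dual classes}
(\omega|_M)\frown v=[x_0]\quad\text{in }H_0(M),\qquad x_0\in M.
\end{equation}
Let $\cB_m$ be the barycenter spaces of $M$, with $\cB_0:=\emptyset$. Let $\cU_m:=\cB_m\smallsetminus\cB_{m-1}$ be the set of measures with exactly $m$ atoms, and define
$$\pi:\cU_m\to\Sigma_m,\qquad\pi\Big(\sum_{i=1}^mt_i\delta_{x_i}\Big):=\frac1m\sum_{i=1}^m\delta_{x_i}.$$
The moments of order at most $2m$ embed $(\cB_m,\cB_{m-1})$ in a Euclidean space as a pair of compact semialgebraic sets. So this is a polyhedral pair, and $\dim\cB_m\leq\nu_m:=m(d+1)-1$.

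We use Borel--Moore homology $H^{\BM}_*$, that is, homology with locally finite chains; see \cite[Chapter V]{br}. Thus $H_*(\cB_m,\cB_{m-1})=H_*^{\BM}(\cU_m)$. Borel--Moore classes can be restricted to open subsets and capped with ordinary cohomology classes, and these two operations commute. For a finite covering $p$, lifting simplices defines a map $p^*$ on $H_*^{\BM}$ and a transfer $\tr$ in cohomology, and
\begin{equation}\label{eq:projection}
\tr(\alpha)\frown\beta=p_*(\alpha\frown p^*\beta).
\end{equation}
For $m\geq2$, the map $a:\overline\Omega\times\Sigma_{m-1}\to\Sigma_m$ that adds a point to an unordered $(m-1)$-tuple is a ramified covering, and it also has a transfer. Indeed, $a$ is proper with finite fibers, so $H^*(\overline\Omega\times\Sigma_{m-1})=H^*(\Sigma_m;a_*\F)$, and summing over the fibers with multiplicities is a morphism of sheaves $a_*\F\to\F$. Over the tuples of distinct points this is the transfer of an ordinary covering. We define
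$$\omega_m:=\tr(\omega\times1)\in H^d(\Sigma_m).$$

When $\F=\Z_2$ and $M$ is a closed manifold, the next lemma is due to Bahri and Coron \cite{bc}. For the role of the parity of $d$ in the top homology of barycenter spaces, see \cite{kk}.

\begin{lemma}\label{lem:barycenter}
There are classes $\beta_m\in H_{\nu_m}(\cB_m)$ such that $\beta_1=v$ and
$$\partial\big(\pi^*\omega_m\frown\beta_m|_{\cU_m}\big)=\pm\beta_{m-1}\qquad\text{for every }m\geq2,$$
where $\partial:H_*(\cB_m,\cB_{m-1})\to H_{*-1}(\cB_{m-1})$ is the connecting homomorphism.
\end{lemma}

\begin{proof}
Let $F_m\subset M^m$ be the set of tuples of distinct points and let $\Delta$ be the open $(m-1)$-simplex. The symmetric group $\mathfrak S_m$ acts freely on $F_m\times\Delta$, with quotient $\cU_m$. Consider
$$\alpha_m:=(v\times\cdots\times v\times[\Delta])|_{F_m\times\Delta}\in H^{\BM}_{\nu_m}(F_m\times\Delta).$$
A transposition multiplies $v\times\cdots\times v$ by $(-1)^d$ and $[\Delta]$ by $-1$. So $\alpha_m$ is invariant, by \eqref{eq:parity}. Triangulate $\cU_m$ and lift the triangulation. There are no simplices of dimension larger than $\nu_m$, so classes of degree $\nu_m$ are the same as locally finite simplicial cycles. Hence $\alpha_m$ is the lift of a unique class in $H_{\nu_m}^{\BM}(\cU_m)$. For $m\geq2$ we have $\dim\cB_{m-1}\leq\nu_m-2$, so this class is the restriction of a unique $\beta_m\in H_{\nu_m}(\cB_m)$. For $m=1$ it is $v$.

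Let $m\geq2$ and $Y:=\cB_{m-1}\times M$. Consider the map of pairs
$$\Pi:(Y\times[0,1],Y\times\{0,1\})\to(\cB_m,\cB_{m-1}),\qquad\Pi(\mu,x,s):=(1-s)\mu+s\delta_x.$$
The open set
$$\widetilde\cU:=\Pi^{-1}(\cU_m)=\{(\mu,x,s):\mu\in\cU_{m-1},\ x\notin\supp\,\mu,\ 0<s<1\}$$
is the quotient of $F_m\times\Delta$ by $\mathfrak S_{m-1}$. The restriction $p:\widetilde\cU\to\cU_m$ of $\Pi$ is an $m$-sheeted covering, namely the pullback of $a$ by $\pi$. Thus $\pi^*\omega_m=\tr(e^*\omega)$, where $e(\mu,x,s):=x$. If $\iota$ is the fundamental class of $(0,1)$, then
$$p^*(\beta_m|_{\cU_m})=\pm(\beta_{m-1}\times v\times\iota)|_{\widetilde\cU},$$
because both sides are top-dimensional cycles that lift to $\pm\alpha_m$. From \eqref{eq:projection} and \eqref{eq:dual classes} we deduce that
$$\pi^*\omega_m\frown\beta_m|_{\cU_m}=\pm\,p_*\big((\beta_{m-1}\times[x_0]\times\iota)|_{\widetilde\cU}\big)=\pm\,\Pi_*(\beta_{m-1}\times[x_0]\times\iota).$$
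In the last term, $\beta_{m-1}\times[x_0]\times\iota$ is viewed as a class of the pair $(Y\times[0,1],Y\times\{0,1\})$. Now, $\Pi(\cdot,x_0,0)$ is the identity of $\cB_{m-1}$, the map $\Pi(\cdot,x_0,1)$ is constant, and $\beta_{m-1}$ has positive degree. Hence the boundary of this class is $\pm\beta_{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step2}]
By $(F_2)$, it suffices to find a nontrivial solution. Suppose that there is none, so that Lemma \ref{lem:deformation} is available. Let $\Phi_\eps$ and $m_0$ be given by Proposition \ref{prop:test} for the polyhedron $M$. In what follows, $m$ ranges over $1,\ldots,m_0$.
\smallskip

\textbf{Step 1:} Choice of the parameters.

Each $\Sigma_m$ is a compact polyhedron, hence an absolute neighborhood retract. So there are $\sigma>0$ and retractions
$$r_m:O_m:=\{\mu\in\mathrm{Prob}(\overline\Omega):W(\mu,\Sigma_m)<\sigma\}\to\Sigma_m.$$
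By Lemma \ref{lem:deformation}$(b)$ and \eqref{eq:weights}, we may fix $\eta\in(0,\frac12)$ such that
\begin{align}
\mathcal E(\rho)\leq m+\eta\ \text{ and }\ \mathcal E(T\rho)\geq m-\eta\quad&\Longrightarrow\quad\rho\in O_m,\label{eq:choice1}\\
N(t)\geq m-2\eta\quad&\Longrightarrow\quad W(\mu,\pi(\mu))<\tfrac\sigma2\label{eq:choice2}
\end{align}
for all $\rho\in\cP$ and all $\mu=\sum_{i=1}^mt_i\delta_{x_i}\in\cU_m$. Next we fix $\eps$ so small that $\Phi:=\Phi_\eps$ satisfies $\max_{\cB_{m_0}}\mathcal E\circ\Phi<m_0$ and
\begin{equation}\label{eq:choice3}
W(\Phi(\mu),\mu)<\tfrac\sigma2\qquad\text{and}\qquad\mathcal E(\Phi(\mu))\leq N(t)+\eta\qquad\text{for all }\mu=\sum_{i=1}^mt_i\delta_{x_i}\in\cB_m.
\end{equation}
Finally, we set $\eta_m:=\eta$ for $m<m_0$, and we choose $\eta_{m_0}\in(0,\eta]$ with $\max_{\cB_{m_0}}\mathcal E\circ\Phi<m_0-\eta_{m_0}$. Define
$$L_m:=\cP^{\leq m+\eta_m},\qquad A_m:=\{\rho\in L_m:\mathcal E(T\rho)<m-\eta_m\},\qquad V_m:=L_m\cap O_m.$$
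The sets $A_m$ and $V_m$ are open in $L_m$, and they cover it by \eqref{eq:choice1}. Moreover,
\begin{equation}\label{eq:inclusions}
\Phi(\cB_m)\subset L_m,\qquad A_1=\emptyset,\qquad L_{m-1}\subset A_m\ \text{ if }m\geq2,\qquad\Phi(\cB_{m_0})\subset A_{m_0}.
\end{equation}

\textbf{Step 2:} For $m\geq2$, the inclusion induces an injective map $H_*(L_m,L_{m-1})\to H_*(L_m,A_m)$.

We apply Lemma \ref{lem:deformation}$(a)$ to the interval $[m-1+\eta_{m-1},\,m-\eta_m]$. It shows that some iterate of $T$ is a map of pairs $(L_m,A_m)\to(L_m,L_{m-1})$. By Lemma \ref{lem:homotopy}, its composition with the inclusion is homotopic to the identity of the pair $(L_m,L_{m-1})$.
\smallskip

\textbf{Step 3:} For every $m$, the class $\Phi_*\beta_m$ is nonzero in $H_{\nu_m}(L_m,A_m)$.

Consider the open set $\cU_m':=\{\mu\in\cU_m:W(\Phi(\mu),\pi(\mu))<\sigma\}$. If $\mu\in\cU_m'$, the segment from $\Phi(\mu)$ to $\pi(\mu)$ lies in $O_m$. Hence $\Phi(\cU_m')\subset V_m$ and
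\begin{equation}\label{eq:homotopic}
r_m\circ\Phi\simeq\pi\qquad\text{as maps }\cU_m'\to\Sigma_m.
\end{equation}
For $m=1$ we have $\cU_1'=\cB_1=M$, $V_1=L_1$ and $A_1=\emptyset$, and $\pi$ is the inclusion $M\hookrightarrow\overline\Omega$. Since $v$ is nonzero in $H_d(\overline\Omega)$, the assertion follows from \eqref{eq:homotopic}.

Let $m\geq2$ and assume that the assertion holds for $m-1$. In particular, $\Phi_*\beta_{m-1}\neq0$ in $H_*(L_{m-1})$. Set $\gamma:=\pi^*\omega_m\frown\beta_m|_{\cU_m}\in H_*(\cB_m,\cB_{m-1})$. By Lemma \ref{lem:barycenter}, $\partial\Phi_*\gamma=\pm\Phi_*\beta_{m-1}\neq0$. So $\Phi_*\gamma$ is nonzero in $H_*(L_m,L_{m-1})$ and, by Step 2, also in $H_*(L_m,A_m)$.

The set $Z:=\{\mu\in\cB_m:\Phi(\mu)\notin A_m\}$ is compact, and it is contained in $\cU_m$ by \eqref{eq:inclusions}. If $\mu=\sum_it_i\delta_{x_i}\in Z$, then
$$N(t)+\eta\geq\mathcal E(\Phi(\mu))\geq\mathcal E(T\Phi(\mu))\geq m-\eta.$$
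So \eqref{eq:choice2} and \eqref{eq:choice3} show that $Z\subset\cU_m'$. We obtain a commutative diagram
$$\begin{array}{ccccc}
H_*(\cB_m,\cB_{m-1})&\longrightarrow&H_*(\cB_m,\cB_m\smallsetminus Z)&\overset{\cong}{\longleftarrow}&H_*(\cU_m',\cU_m'\smallsetminus Z)\\[3pt]
\big\downarrow{\scriptstyle\Phi_*}&&\big\downarrow{\scriptstyle\Phi_*}&&\big\downarrow{\scriptstyle\Phi_*}\\[3pt]
H_*(L_m,L_{m-1})&\longrightarrow&H_*(L_m,A_m)&\overset{\cong}{\longleftarrow}&H_*(V_m,V_m\cap A_m),
\end{array}$$
in which the isomorphisms are given by excision. Let $\beta'$ and $\gamma'$ be the images of $\beta_m|_{\cU_m}$ and $\gamma$ in $H_*(\cU_m',\cU_m'\smallsetminus Z)$. The top row is the natural map $H_*^{\BM}(\cU_m)\to H_*(\cU_m,\cU_m\smallsetminus Z)$ followed by excision, and it commutes with cap products by classes in $H^*(\cU_m)$. Thus $\gamma'=\pi^*\omega_m\frown\beta'$. By \eqref{eq:homotopic}, $\pi^*\omega_m=\Phi^*r_m^*\omega_m$ on $\cU_m'$. The naturality of the cap product now gives
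$$0\neq\Phi_*\gamma'=r_m^*\omega_m\frown\Phi_*\beta'\qquad\text{in }H_*(V_m,V_m\cap A_m).$$
Hence $\Phi_*\beta'\neq0$, which is the assertion for $m$.
\smallskip

For $m=m_0$, Step 3 contradicts the last inclusion in \eqref{eq:inclusions}. Therefore \eqref{eq:problem} has a nontrivial solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the theorem of Jerison and Lee \cite{jl}, every entire solution on $\Hn$ is obtained from a fixed multiple of $((1+|z|^2)^2+t^2)^{-n/2}$ by the action of $\cG$, and is an extremal for \eqref{eq:sobolev}. So $\Hn$ satisfies $(E)$, and Theorem \ref{thm:step2} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H1}]
By Theorem \ref{thm:main}, it is enough to recall why a bounded $\cC^{1,1}$ domain $\Omega\subset\R^3$ with $H_j(\Omega;\Z)=0$ for all $j\geq1$ is contractible. By Lefschetz duality, $\partial\Omega$ has the homology of $\mathbb S^2$, so it is a two-sphere. It splits $\mathbb S^3$ into $\overline\Omega$ and $\mathbb S^3\smallsetminus\Omega$, and van Kampen's theorem shows that $\Omega$ is simply connected. The theorems of Hurewicz and Whitehead then imply that $\Omega$ is contractible.
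\end{proof}

\end{document}
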